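# Approximate Nash Equilibria Need Not Exist in Concurrent Stochastic Reachability and Safety Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study concurrent stochastic games (CSGs) in which each of several players has a reachability or safety objective. Strategies observe the history of states, but not the actions of the other players. In the two-player zero-sum case, ε-optimal strategies exist and value iteration approximates the value. Whether ε-Nash equilibria always exist for more players is a long-standing question. Earlier counterexamples rule out only exact or memoryless equilibria.

We answer the question negatively. We give a game with three players, two actions each and one non-terminal state that has no 1/1000-equilibrium. This remains true with unbounded memory, recall of one's own actions and public randomization. All three objectives can be reachability objectives, but one is enough. We also give a version without chance moves, and show that it is undecidable whether a concurrent reachability game has ε-equilibria for all ε > 0.

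## I. Introduction

*Concurrent stochastic games.* In a CSG, the players repeatedly choose actions at the same time. The current state and the chosen actions determine a distribution over the next state. A play is the resulting sequence of states, and a strategy maps the states seen so far to a distribution over actions [2], [3], [4]. A player therefore learns about the others' actions only through their effect on the state. Each player wants either to reach a set of states or to stay within one.

*The equilibrium problem.* For two players with opposite objectives, the game has a value and both players have ε-optimal strategies [5]. Value iteration (VI) approximates the value from below. Grobelna, Křetínský and Weininger [1] added an over-approximation in order to obtain a stopping criterion.

VI is also used to compute equilibria of games with more players, under assumptions that force the play to terminate [6]. To carry the programme of [1] over to that setting without such assumptions, one must first know that there is something to approximate. Exact equilibria can be absent already in the zero-sum case [5], so the question is:

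> Does every CSG with reachability objectives have an ε-Nash equilibrium for every ε > 0?

The question goes back at least to 2004 [3] and is still listed as open in 2026 [7].

*Problem and our contribution.* We show that the answer is no in the observation model just described. Our counterexample adds a second runner to the Hide-or-Run game [2], [5], a variant of which is the running example of [1]. On this game, VI reaches a fixpoint after one step, although no approximate equilibrium exists.

The observation model matters. If all actions are announced after each round, our game has ε-equilibria by a theorem of Solan [8]. Our results do not bear on the existence problem for games with announced actions, for which see [9].

*Technical challenge.* Every finite-horizon truncation of the game has an exact equilibrium, and so does every discounted version. Hence no argument about a bounded number of rounds can work. We must also exclude profiles with arbitrarily small, time-dependent probabilities and arbitrary threats off the equilibrium path. We do so by tracking best-response values instead of payoffs, and by charging the regret of the players to *pairs* of rounds.

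*Summary of our contribution.*

- A three-player CSG without a 1/1000-equilibrium (Thm. 4). With one non-terminal state, neither the number of players nor the number of reachability objectives can be lowered (Rem. 5).
- A three-player CSG without chance moves that has no 1/3000-equilibrium (Thm. 13).
- Undecidability of whether a concurrent reachability game has ε-equilibria for all ε > 0 (Thm. 16).

### A. Related Work

*Available existence results.* If all objectives are safety objectives, an exact equilibrium exists [10]. The same holds for turn-based games with Borel objectives [3]. Two-player games with one non-terminal state and terminal payoffs have memoryless ε-equilibria [11].

With announced actions, ε-equilibria exist in two-player games [12] and in three-player games with one non-terminal state [8]. Those constructions run statistical tests on the observed actions. Bouyer, Markey and Stan obtain existence for a weaker notion of equilibrium in which deviations are imprecise [13].

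*Previous attempts.* Memoryless ε-equilibria for all concurrent reachability games were claimed in [3]. Examples of Flesch, Thuijsman and Vrieze [14] and of Simon [15] show that memory is needed; see the discussion by Hansen and Raskin [16]. Both examples do have ε-equilibria. Thm. 4 shows that the claim cannot be repaired by allowing memory.

*Further directions of related work.* The closest non-existence result we know is Coulomb's [17]: a zero-sum limit-average game can lack a value when actions are unobserved. There, the payoff depends on actions that leave no trace. For ω-regular objectives on states this cannot happen, and zero-sum games have a value [18].

Laraki, Solan and Vieille [19] give a three-player timing game without ε-equilibria, but in continuous time. Undecidability is known for exact equilibria [4], [20], [21], and we use it in Sec. V-C.

## II. Preliminaries

### A. Concurrent Stochastic Games

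*Games and objectives.* A CSG with players $1,\dots,n$ has a finite set of states, an initial state, and a finite non-empty set of actions for each player at each state. A transition function $\delta$ maps a state and an action profile to a distribution over states. A state is *terminal* if no action profile leaves it.

A *play* is an infinite sequence of states. Each player has a reachability objective $\Diamond T$ (visit $T$) or a safety objective $\Box F$ (never leave $F$). A player's *payoff* is the probability that the play satisfies this objective.

*Strategies.* A *state-based* strategy maps each finite sequence of states to a distribution over the actions available at its last state. We also allow two optional resources.

- *Recall:* a strategy may depend on the player's own earlier actions.
- *Public randomization:* before each round, all players see a signal from a countable set. Its distribution depends only on the earlier signals.

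A strategy is *public* if it depends only on states and signals. Without signals, the public strategies are the state-based ones.

**Definition 1 (ε-equilibrium).** A strategy profile is an *ε-equilibrium* if no player can increase their payoff by more than ε by changing their own strategy.

Extra resources enlarge both the set of profiles and the set of deviations, so non-existence does not automatically pass from one model to another. In Thm. 4 we therefore allow both resources in the profile and use only public deviations.

**Example 2 (Two-Runners).** Players 1 and 2 are *runners*, with actions hide and run. Player 3 is the *thrower*, who aims at runner 1 or at runner 2. There is an initial state $s$ and there are terminal states $\ell_1,\ell_2,\ell_3$, where $\ell_i$ means that player $i$ is the only loser.

If both runners hide, the game stays in $s$. Otherwise it ends as follows. Here and throughout, $\{j,k\}=\{1,2\}$.

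| Runners | Thrower aims at | With probability 4/5 | With probability 1/5 |
|---|---|---|---|
| $j$ runs, $k$ hides | $j$ | $\ell_j$ | $\ell_k$ |
| $j$ runs, $k$ hides | $k$ | $\ell_3$ | $\ell_k$ |
| both run | $j$ | $\ell_j$ | $\ell_3$ |

Player 1 has the objective $\Diamond\{\ell_2,\ell_3\}$. Each player $i\in\{2,3\}$ has either the objective of reaching a terminal state other than $\ell_i$, or the objective of avoiding $\ell_i$. This gives four variants, which differ only in who wins the play $s^\omega$.

We use three properties of the table.

- A runner who runs wins with probability 1 if not aimed at, and with probability $1/5$ if aimed at, whatever the other runner does.
- A runner who hides while the other runs wins with probability $4/5$.
- Suppose the runners run with probabilities $p^1,p^2$. Aiming at $j$ wins in this round with probability $p^j(1-p^k)+\frac15p^k(1-p^j)+\frac45p^jp^k$. This exceeds the result of aiming at $k$ by $\frac45(p^j-p^k)$. △

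### B. Value Iteration

Suppose all objectives are to reach sets of terminal states. A valuation $v$ assigns a payoff vector to each state. It defines a one-shot game at each state $s$, in which the action profile $a$ pays $\sum_{s'}\delta(s,a)(s')\,v(s')$.

*Equilibrium VI* starts from the indicator vectors of the target sets. It repeatedly replaces each $v(s)$ by the payoff of a Nash equilibrium of the one-shot game at $s$. After $t$ iterations, this is an equilibrium payoff of the game with horizon $t$.

**Example 3 (VI stabilizes at once).** Take Two-Runners with three reachability objectives, and suppose both runners have the same continuation payoff $c<1$.

In a one-shot equilibrium we cannot have $p^j>p^k$. The thrower would aim at $j$, so $k$ would run with probability 1. Hence $p^1=p^2=p$. Running pays the two runners $3/5$ on average, and hiding pays each of them $\frac45p+(1-p)c$.

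For $c=0$ this forces $p=3/4$, and for $c=3/5$ it forces $p=0$. Thus every iterate after the initial one equals $(3/5,\,3/5,\,27/40)$ at $s$. In the corresponding finite-horizon equilibria, both runners hide until the last round. △

## III. Non-existence of Equilibria: Overview

**Theorem 4 (No approximate equilibrium).** *Consider any variant of Two-Runners and any strategy profile, possibly with recall and public randomization. Some player has a public strategy that increases their payoff by more than $1/1000$.*

The proof makes three observations quantitative.

1. *Somebody has to run.* Runner 1 loses the play $s^\omega$, and running wins with probability at least $1/5$.
2. *One runner cannot be the likelier one to run.* The thrower would aim at that runner, and the other runner could then win for certain by running.
3. *The runners cannot be equally likely to run.* Running pays them $3/5$ on average, while waiting for the other pays $4/5$. As in a war of attrition, each prefers to outlast the other.

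**Remark 5 (Minimality).** With two players and one non-terminal state, memoryless ε-equilibria exist [11]. With no reachability objective, exact equilibria exist [10]. Two-Runners needs only three players and one reachability objective.

**Remark 6 (What restores equilibria).** Consider the variant with three reachability objectives. If aims are announced, runner 1 can run with a tiny probability in each round while the thrower aims uniformly. The thrower is kept honest by a frequency test, in the manner of [8].

A mediator who sends *private* messages also helps, as in [22]. The mediator secretly tells a uniformly chosen runner to run in round 1, and the thrower aims uniformly. If the game does not end, the other runner hides forever and the thrower is told to aim at the disobedient one. Thm. 4 shows that public signals cannot replace either device.

## IV. The Core of the Problem: Nobody Can Run

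Fix a variant of Two-Runners and a profile in which no player gains more than ε by a public deviation. Put $\eta:=5\varepsilon/4$.

### A. Describing the Profile

Expectations are taken over the public signals, and $\mathbb E_t$ conditions on the signals up to round $t$. A process is *adapted* if its value at $t$ depends only on those signals. Without signals, all quantities below are plain numbers and the expectations can be ignored.

Given the signals, and given that the game is still in $s$ in round $t$, let $p^j_t$ be the probability that runner $j$ runs. Let $y^j_t$ be the probability that $j$ is *not* aimed at, so that $y^1_t+y^2_t=1$. Define

$$
\alpha_t:=1-(1-p^1_t)(1-p^2_t),\qquad Q_t:=\prod_{u<t}(1-\alpha_u),\qquad Q_\infty:=\lim_{t\to\infty}Q_t .
$$

Thus $Q_t$ is the probability of still being in $s$ in round $t$. We split each running probability into a common part and an excess:

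$$
m_t:=\min(p^1_t,p^2_t),\qquad d^j_t:=p^j_t-m_t,\qquad d_t:=d^1_t+d^2_t .
$$

We rescale the runners' payoffs by $x\mapsto(5x-1)/4$. Running then pays 0 when aimed at and 1 otherwise. Hiding while the other runs pays $3/4$. The play $s^\omega$ pays runner $j$ an amount $\nu^j$, where $\nu^1=-1/4$ and $\nu^2\in\{-1/4,1\}$. On this scale, no runner gains more than $\eta$ by a public deviation.

**Lemma 7 (Payoffs; proof in App. A).** *The processes $p^j,y^j$ are adapted, and a player's deviation does not change the processes of the other players. The rescaled payoff of runner $j$ is*

$$
U^j=\mathbb E\Big[\sum_tQ_tc^j_t+\nu^jQ_\infty\Big],\qquad c^j_t:=p^j_ty^j_t+\tfrac34\,p^k_t(1-p^j_t).
$$

*By always aiming at the likelier runner, the thrower gains $\frac45\,\mathbb E\sum_tQ_te_t$, where $e_t:=d^1_ty^1_t+d^2_ty^2_t$.*

### B. Local Regrets

Let $w^j_t$ be the best-response value of runner $j$ in round $t$. That is, it is the supremum over $j$'s public strategies of the rescaled payoff in the game started at $s$ in round $t$, given the signals so far. The other players follow $(p^k_u,y^j_u)_{u\ge t}$. This is defined even if $Q_t=0$, which is how threats off the equilibrium path are taken into account.

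The runner can run now, or hide now and continue almost optimally. Hence

$$
0\le y^j_t\le w^j_t\le1,\qquad w^j_t\ge h^j_t:=\tfrac34\,p^k_t+(1-p^k_t)\,\mathbb E_tw^j_{t+1}. \tag{1}
$$

The thrower cannot aim at both runners, so

$$
z_t:=w^1_t+w^2_t-1\ \ge\ 0. \tag{2}
$$

Define the *local regret* of runner $j$ as $r^j_t:=w^j_t-p^j_ty^j_t-(1-p^j_t)h^j_t$. By (1) and the definition of $h^j_t$,

$$
r^j_t\ \ge\ p^j_t(w^j_t-y^j_t)\ \ge\ 0,\qquad w^j_t=c^j_t+r^j_t+(1-\alpha_t)\,\mathbb E_tw^j_{t+1}. \tag{3}
$$

**Lemma 8 (Total regret is small).** *We have*

$$
\mathbb E\sum_tQ_te_t\le\eta,\qquad \mathbb E\sum_tQ_tr^j_t\le\eta\quad(j=1,2),\qquad \mathbb E\,Q_\infty\le4\eta .
$$

*Proof.* The first bound follows from Lem. 7. Iterating the equation in (3) gives, for every $T$,

$$
\mathbb E\,w^j_1=\mathbb E\sum_{t<T}Q_t(c^j_t+r^j_t)+\mathbb E\,[Q_Tw^j_T].
$$

The last term is non-negative. If $\nu^j=1$, hiding forever shows that $w^j_T\ge\mathbb E_T\prod_{u\ge T}(1-p^k_u)$, so the last term is at least $\mathbb E\,Q_\infty$. In both cases it is at least $\max(\nu^j,0)\,\mathbb E\,Q_\infty$.

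Let $T\to\infty$ and subtract $U^j$. Since $\mathbb E\,w^j_1\le U^j+\eta$, we obtain

$$
\eta\ \ge\ \mathbb E\sum_tQ_tr^j_t+\big(\max(\nu^j,0)-\nu^j\big)\,\mathbb E\,Q_\infty .
$$

Both terms on the right are non-negative. For $j=1$, the coefficient of $\mathbb E\,Q_\infty$ is $1/4$. ∎

Next we divide the regret between the excess part and the common part of the running probabilities. Put

$$
X:=\mathbb E\sum_tQ_t\,(d^1_tw^1_t+d^2_tw^2_t),\qquad Y:=\mathbb E\sum_tQ_t\,m_tz_t .
$$

**Lemma 9 (The cost of running).** $X+Y\le3\eta$.

*Proof.* By (3), $p^j_t=m_t+d^j_t$ and $y^1_t+y^2_t=1$,

$$
r^1_t+r^2_t+e_t\ \ge\ \sum_j(m_t+d^j_t)(w^j_t-y^j_t)+\sum_jd^j_ty^j_t\ =\ m_tz_t+\sum_jd^j_tw^j_t .
$$

Multiply by $Q_t$, sum over $t$, and apply Lem. 8. ∎

### C. Charging Regret to Pairs of Rounds

Lem. 9 does not yet forbid running, because $w^j_t$ and $z_t$ can vanish. However, running in a later round raises these quantities in all earlier rounds. The next lemma captures this effect.

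**Lemma 10 (Pairs of rounds).** *Let $x,f,g$ be adapted processes such that $x$ is bounded and non-negative, $g\ge0$, $\sum_tQ_tg_t\le1$ and $\mathbb E\sum_tQ_t|f_t|<\infty$. Suppose that $x_t\ge f_t+(1-\alpha_t)\,\mathbb E_tx_{t+1}$ for all $t$. Then*

$$
\mathbb E\sum_tQ_tg_tx_t\ \ge\ \mathbb E\sum_{t\le u}(Q_tg_t)(Q_uf_u).
$$

*Proof.* Iterate the assumed inequality and drop the non-negative remainder. This gives

$$
x_t\ \ge\ Q_tx_t\ \ge\ \mathbb E_t\sum_{u\ge t}Q_uf_u .
$$

Multiply by $Q_tg_t$, which is non-negative and known in round $t$. Then take expectations and sum over $t$. The double sum is absolutely integrable by the assumptions on $f$ and $g$. ∎

Define the total excess and common running masses by

$$
D^j:=\sum_tQ_td^j_t,\qquad D:=D^1+D^2,\qquad M:=\sum_tQ_tm_t .
$$

Since $m_t+d_t\le\alpha_t$ and $\sum_tQ_t\alpha_t=1-Q_\infty$, we have $M+D\le1$. We also use that $\sum_{t\le u}a_ta_u\ge\frac12(\sum_ta_t)^2$ for non-negative $a_t$.

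**Lemma 11 (Little excess running).** $\mathbb E\,D^2\le16X+32\eta$.

*Proof.* By (3),

$$
1-w^k_t=(\alpha_t-c^k_t-r^k_t)+(1-\alpha_t)\,\mathbb E_t(1-w^k_{t+1}).
$$

Moreover,

$$
\alpha_t-c^k_t=p^k_t(1-y^k_t)+\tfrac14\,p^j_t(1-p^k_t)\ \ge\ \tfrac14\,d^j_t .
$$

So Lem. 10 applies with $x=1-w^k$, $f=\frac14d^j-r^k$ and $g=d^j$. By (2) we have $w^j_t\ge1-w^k_t$. Together with $D^j\le1$ and Lem. 8, this gives

$$
\mathbb E\sum_tQ_td^j_tw^j_t\ \ge\ \tfrac18\,\mathbb E\,(D^j)^2-\mathbb E\Big[D^j\sum_uQ_ur^k_u\Big]\ \ge\ \tfrac18\,\mathbb E\,(D^j)^2-\eta .
$$

Add these inequalities for $j=1,2$ and use $(D^1)^2+(D^2)^2\ge\frac12D^2$. The result is $X\ge\frac1{16}\mathbb E\,D^2-2\eta$. ∎

**Lemma 12 (Little common running).** $\mathbb E\,M^2\le\mathbb E\,D^2+8Y$.

*Proof.* Let $P_t:=\max(p^1_t,p^2_t)=m_t+d_t$. Add the inequalities $w^j_t\ge h^j_t$ from (1), and bound both factors $1-p^k_t$ from below by $1-P_t$. This gives

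$$
1+z_t\ \ge\ \tfrac34(P_t+m_t)+(1-P_t)(1+\mathbb E_tz_{t+1}).
$$

Since $z_{t+1}\ge0$ and $1-P_t\ge1-\alpha_t$, it follows that

$$
z_t\ \ge\ \tfrac12m_t-\tfrac14d_t+(1-\alpha_t)\,\mathbb E_tz_{t+1}.
$$

Apply Lem. 10 with $x=z$, $f=\frac12m-\frac14d$ and $g=m$:

$$
Y\ \ge\ \mathbb E\big[\tfrac14M^2-\tfrac14MD\big]\ \ge\ \tfrac18\,\mathbb E\,[M^2-D^2].
$$

The last step uses $MD\le\frac12(M^2+D^2)$. ∎

*Proof of Thm. 4.* By Lems. 9, 11 and 12, both $\mathbb E\,D^2$ and $\mathbb E\,M^2$ are at most $16(X+Y)+32\eta\le80\eta$.

Since $\alpha_t\le p^1_t+p^2_t=2m_t+d_t$, we have $1-Q_\infty\le2M+D$. Take expectations, and use Jensen's inequality and Lem. 8:

$$
1\ \le\ 3\sqrt{80\eta}+4\eta .
$$

For $\varepsilon=1/1000$ we have $\eta=1/800$. The right-hand side is then $3\sqrt{0.1}+0.005<0.96$, a contradiction. ∎

## V. Consequences of Non-existence

### A. Games without Chance Moves

Chance moves can be simulated by win-lose matrix games, as noted in [16]. In Two-Runners this needs no additional player, because each chance move decides only which of two players loses.

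**Theorem 13 (Deterministic games; proof in App. B).** *There is a CSG with three players, deterministic transitions and reachability objectives that has no $1/3000$-equilibrium. This holds with or without recall and public randomization.*

*Proof sketch.* Replace each chance move by a zero-sum duel between the two possible losers. Each of them can secure the original probability by playing uniformly. An ε-equilibrium of the new game then induces a $3\varepsilon$-equilibrium of Two-Runners. ∎

### B. Other Objectives and Perturbations

**Remark 14.** Three further statements follow directly from Thm. 4.

- *Other objectives.* Reaching a set of terminal states is a special case of a Büchi, parity or limit-average objective. So ε-equilibria need not exist for these objectives either. In the limit-average version, the players observe all states and all stage payoffs. For two-player zero-sum games, this information suffices for the value to exist [23].
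- *Markov strategies.* Even if actions are announced, Two-Runners has no $1/1000$-equilibrium in strategies that depend only on the state and the round number. The example of [14] does have an equilibrium of this kind.
- *Perturbations.* Change each of the six distributions over terminal states by at most $\theta$ in total variation. Every payoff then changes by at most $\theta$. For $\theta\le1/2000$, the perturbed game has no $(1/1000-2\theta)$-equilibrium.

### C. Undecidability

Since existence can fail, one would like to test for it. We show that this is impossible, starting from the following known result. A game is *stopping* if a terminal state is reached almost surely under every profile.

**Theorem 15 (Ummels and Wojtczak [20]; see [21] for the formulation with stopping games).** *The following problem is undecidable. The input is a 10-player stopping game with observable actions, rational transition probabilities and rational terminal payoffs, together with rational bounds $a_i\le b_i$. The question is whether the game has a Nash equilibrium in which the payoff of each player $i$ lies in $[a_i,b_i]$.*

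**Theorem 16 (Undecidability; proof in App. C).** *It is undecidable whether a given CSG with reachability objectives has an ε-equilibrium for every $\varepsilon>0$. This holds for state-based strategies, with or without recall, and for 33 players. It holds even under the promise that the game has an exact equilibrium whenever the answer is yes.*

*Proof sketch.* We use the standard device of outside options, as in [4], [20]. For each payoff bound we add a player who profits from diverting the play into Two-Runners when that bound is violated. By Thm. 4, an ε-equilibrium enters Two-Runners with probability $O(\varepsilon)$. As $\varepsilon\to0$, we obtain an exact equilibrium of the stopping game that satisfies the bounds. ∎

## VI. Conclusion and Future Work

Concurrent reachability games with three players need not have approximate Nash equilibria when actions are seen only through the states. A stopping criterion for equilibrium VI therefore cannot guarantee an ε-equilibrium on all such games, as it can guarantee an ε-approximation of the value in the zero-sum case. Thm. 16 shows that the games with ε-equilibria for all ε cannot even be recognized.

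We have not settled the case of two players and several non-terminal states, where the known existence proof [12] assumes announced actions. We have also not optimized the constant $1/1000$ or the number of players in Thm. 16.

## Appendix A. Proof of Lemma 7

Until the game ends, the state history is $s\cdots s$ and all past actions of the runners are hide. So, even with recall, a runner's probability of running in round $t$ is a function of the signals up to $t$. This function is $p^j_t$.

Fix the signal sequence. Generate in advance the infinite sequence of aims that the thrower would choose if the state remained $s$. With recall, these aims may be correlated with each other. However, the sequence is independent of the runners' randomization, and the law of its $t$-th entry depends only on the signals up to $t$. This law is $y_t$. Each of the three processes is determined by one player's strategy alone.

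Whether the game reaches round $t$ depends only on the runners' earlier actions. Given the signals, it happens with probability $Q_t$ and is independent of all aims. Conditional on this event, the three actions in round $t$ are independent, with laws given by $p^1_t$, $p^2_t$ and $y_t$. Summing over the round in which the game ends gives the formula for $U^j$.

Finally, let the thrower always aim at a runner with maximal $p^j_t$. This is a public strategy, and it changes neither $Q_t$ nor the probability of $s^\omega$. Suppose $p^j_t>p^k_t$. The original strategy aims at $k$ with probability $y^j_t$, and by Ex. 2 doing so loses $\frac45d^j_t$. So the gain in round $t$ is $\frac45Q_te_t$. If $p^1_t=p^2_t$, both the gain and $e_t$ are zero. ∎

## Appendix B. Proof of Theorem 13

Let $G$ be Two-Runners with three reachability objectives. Each terminating action profile of $G$ leads to some $\ell_a$ with probability $4/5$ and to some $\ell_b$ with probability $1/5$, where $a\ne b$.

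In the game $G'$, this profile instead leads deterministically to a *duel* state. There, players $a$ and $b$ each choose a number in $\{1,\dots,5\}$. The game moves to $\ell_b$ if the numbers agree and to $\ell_a$ otherwise. If either duellist chooses uniformly, the outcome has the same distribution as in $G$.

Let $\sigma'$ be an ε-equilibrium of $G'$, and let $\sigma$ be the profile of $G$ given by its behaviour at $s$. Write $u'_i$ and $u_i$ for the payoffs of player $i$ under $\sigma'$ and $\sigma$.

By keeping the same behaviour at $s$ and playing uniformly in duels, player $i$ obtains exactly $u_i$ in $G'$. Hence $u'_i\ge u_i-\varepsilon$ for all $i$. Every terminal state has exactly two winners, and the two profiles terminate with the same probability. So $\sum_iu'_i=\sum_iu_i$, and therefore $u'_i\le u_i+2\varepsilon$.

Now take any public deviation of player $i$ in $G$. Combined with uniform play in duels, it earns the same payoff against $\sigma'$ in $G'$ as against $\sigma$ in $G$. That payoff is at most $u'_i+\varepsilon\le u_i+3\varepsilon$. For $\varepsilon=1/3000$, this contradicts Thm. 4. ∎

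## Appendix C. Proof of Theorem 16

Let $H$ and $(a_i,b_i)_{i\le10}$ be an instance of the problem in Thm. 15. We record the last action profile in the state, so that all strategies of $H$ are state-based and recall is redundant. Since $H$ is stopping, a positive affine rescaling of each player's terminal payoffs does not change its equilibria. We may therefore assume that all terminal payoffs $g_i$ and all bounds lie in $[0,1]$.

*Construction.* For each $i$ we add two *monitors*. Each monitor $\mu$ has a terminal payoff function $g_\mu$ on $H$ and a threshold $c_\mu$:

$$
(g_\mu,c_\mu)=(g_i,\ a_i)\qquad\text{or}\qquad(g_\mu,c_\mu)=(1-g_i,\ 1-b_i).
$$

A profile of $H$ satisfies all the bounds exactly when $\mathbb E\,g_\mu\ge c_\mu$ for every monitor $\mu$. We also add three *fresh* players, for a total of $10+20+3=33$.

In the game $G_H$, the monitors move one after another. Each accepts or objects, and the state records the choice.

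- If monitor $\mu$ objects, a chance move visits $\mu$'s target with probability $c_\mu$. The fresh players then play Two-Runners with three reachability objectives. All remaining players lose.
- If all monitors accept, $H$ is played. At each of its terminal states, a chance move selects a set of winners. Each original player $i$ wins with probability $g_i$, each monitor $\mu$ with probability $g_\mu$, and the fresh players lose.

All objectives are reachability objectives, and $G_H$ is computable from the instance.

*From $H$ to $G_H$.* Suppose $H$ has an equilibrium within the bounds. Let all monitors accept, and let the original players follow that equilibrium. No original player gains by deviating. No monitor gains by objecting, since $\mathbb E\,g_\mu\ge c_\mu$. The fresh players cannot influence the play. So $G_H$ has an exact equilibrium.

*From $G_H$ to $H$.* Take an ε-equilibrium of $G_H$ with $\varepsilon<1/3000$. Let $\beta$ be the probability that some monitor objects.

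Finitely many state histories enter Two-Runners. After each of them, Thm. 4 gives some fresh player a conditional gain of more than $1/1000$. A player can combine deviations after different histories. So the three fresh players have deviations whose gains sum to at least $\beta/1000$, which shows that $\beta\le3000\varepsilon$.

Let $\sigma^\varepsilon$ be the profile played in $H$ after all monitors accept. This history has probability $1-\beta>0$, so $\sigma^\varepsilon$ is an $\varepsilon/(1-\beta)$-equilibrium of $H$. Monitor $\mu$ receives at most $\beta+\mathbb E_{\sigma^\varepsilon}g_\mu$, and would receive at least $(1-\beta)c_\mu$ by objecting. Hence

$$
\mathbb E_{\sigma^\varepsilon}\,g_\mu\ \ge\ (1-\beta)c_\mu-\beta-\varepsilon .
$$

Now suppose such equilibria exist for all $\varepsilon>0$. The profiles of $H$ form a countable product of simplices, which is compact and metrizable. So $\sigma^\varepsilon$ converges to some profile $\sigma$ along a sequence $\varepsilon\to0$.

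Because $H$ is finite and stopping, the probability of not terminating within $t$ rounds tends to zero uniformly over all profiles. Payoffs are thus uniform limits of continuous finite-horizon payoffs, and hence continuous. Passing to the limit for each fixed deviation shows that $\sigma$ is a Nash equilibrium of $H$. Passing to the limit in the last display gives $\mathbb E_\sigma g_\mu\ge c_\mu$ for every monitor, so $\sigma$ satisfies the bounds.

Thus $G_H$ has ε-equilibria for all $\varepsilon>0$ if and only if the instance is positive, and in that case it has an exact equilibrium. ∎
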